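# The smallest sets with no unique sum or no unique difference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smallest subset of $\mathbb F_p$ with no unique sum has size $\Theta((\log p)^2)$. This answers Problem 27 in Green's list of open problems. We also prove that the smallest subset of $\mathbb F_p$ with no unique difference has size $(2+o(1))\log_3p$. This solves Feit's problem asymptotically. Both lower bounds hold in every finite abelian group of odd order, with $p$ the least prime factor of the order.

## 1. Introduction

Let $A$ be a finite subset of an abelian group, with $|A|\ge2$.

- $A$ has **no unique sum** if for all $a,b\in A$ there are $c,d\in A$ with $a+b=c+d$ and $\{c,d\}\ne\{a,b\}$.
- $A$ has **no unique difference** if for all $a,b\in A$ there are $c,d\in A$ with $a-b=c-d$ and $(c,d)\ne(a,b)$.

Throughout, $G$ is a nontrivial finite abelian group of odd order, and $p$ is the least prime factor of $|G|$.

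### Unique sums

Let $m(p)$ be the least size of a subset of $\mathbb F_p$ with no unique sum. The problem of finding its order of magnitude was raised by Kopparty and is Problem 27 in Green's list [6].

Bedert [1] proved that $m(p)\ll(\log p)^2$ and that $m(p)/\log p\to\infty$. Cao and Yuan [3] proved $m(p)\gg\log p\log\log p$ and improved the constant in the upper bound. The best previous lower bound is due to Hou and Yang [7]:
$$m(p)\gg(\log p/\log\log p)^2 .$$
We determine the order of magnitude.

**Theorem 1.** *There is an absolute constant $c>0$ such that every $A\subseteq G$ with no unique sum satisfies $|A|\ge c(\log p)^2$. Hence $m(p)=\Theta((\log p)^2)$.*

### Unique differences

Feit asked for the largest $f(p)$ such that every nonempty subset of $\mathbb F_p$ with at most $f(p)$ elements has a unique difference. The best previous bounds known to us are
$$\log_2p\le f(p)\le(2+o(1))\log_3p .$$
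The lower bound is due to Browkin, Diviš and Schinzel [2], and Lev [9] extended it to general groups. The upper bound is due to Straus [13, Theorem 2]. Do Duc and Schmidt [4] proved that Straus's constant is optimal among sets with $A=-A$. We prove that it is optimal among all sets.

**Theorem 2.** *If $A\subseteq G$ has no unique difference and $n=|A|$, then*
$$\log p\le\tfrac n2\log3+O(n^{4/5}\log^2n).$$
*Hence $f(p)=(2+o(1))\log_3p$.*

### Method

A set is *dissociated* if its subset sums are distinct. Let $\dim\Gamma$ be the largest size of a dissociated subset of $\Gamma$, and let $m\Gamma$ be the $m$-fold sumset. The proof of Theorem 1 uses the following estimate.

**Theorem 3.** *If $\Gamma\subseteq G$, $D\geq1$ and $\dim\Gamma\le D$, then $\log|m\Gamma|\ll D\log(2+m/D)$ for all $m\geq 0$.*

The usual counting argument, as in [1, Proposition 1], has an extra term of order $D\log(|\Gamma|/D)$, which we cannot afford. See Shkredov [12] for related estimates.

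Hou and Yang repeatedly merge blocks of $A$ after fixing a few of its elements. Woodruff [14] used a similar recursion for locally decodable codes. The outcome in [7] is a set of $O(\sqrt{|A|})$ generators with polynomially large coefficients, and the size of these coefficients causes the $\log\log p$ loss.

We also merge blocks, but we use far fewer generators with large coefficients. The rest of the structure is measured by the entropy of random sums from $A$, for which we prove a self-improving inequality. Theorem 2 combines two rounds of merging with an extension of the determinant estimate in [4].

**Notation.** Logarithms are natural. The letter $C$ denotes absolute constants that may change from line to line. We write $2\cdot X=\{2x:x\in X\}$, as opposed to $2X=X+X$. A set $X$ is *centred* if $0\in X=-X$. For $Q\subseteq G$, let $|z|_Q$ be the least value of $\sum|c_g|$ over integer representations $z=\sum_{g\in Q}c_gg$, or $\infty$ if there is none.

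## 2. Two tools

We use a standard consequence of the Smith normal form. If an integer matrix of rank $r$ presents an abelian group, then the order of the torsion subgroup divides every $r\times r$ minor. The first lemma is a routine form of rectification (compare [2, 9]).

**Lemma 4.** *Let $Q\subseteq G$ and $h\ge1$ satisfy $(4h)^{|Q|}<p$, and let $T=\{z:|z|_Q\le h\}$. There is a map $\psi:T\to\mathbb R$ with $\psi(0)=0$ such that, for $z_1,\dots,z_4\in T$,*
$$z_1+z_2=z_3+z_4\iff\psi(z_1)+\psi(z_2)=\psi(z_3)+\psi(z_4).$$

*Proof.* Let $\Lambda\le\mathbb Z^Q$ be generated by the vectors of $\ell^1$-norm at most $4h$ that evaluate to $0$ in $G$. By Hadamard's inequality, the torsion subgroup of $\mathbb Z^Q/\Lambda$ has order less than $p$, so it maps trivially to $G$. Thus evaluation factors through the torsion-free quotient. Embed this quotient in $\mathbb R$, and let $\psi(z)$ be the image of a shortest representation of $z$. ∎

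In particular, if $X,Y$ are nonempty and $4^{|X|+|Y|}<p$, then some element of $X+Y$ has exactly one representation in $X\times Y$. To find it, maximize $\psi$ on each set.

**Lemma 5.** *Let $m\geq2$. Consider a graph with at most $m$ vertices whose edges are coloured with at most $m$ colours. One can select $O(m^{4/5}\log m)$ vertices and colours with the following property. Call a vertex dominated if it is selected, or is joined to a selected vertex by an edge of a selected colour. Then each undominated vertex has at most $m^{3/5}$ undominated neighbours. If the graph is complete, all vertices can be dominated.*

*Proof.* Select each vertex and each colour independently with probability $\theta=\min(1,3m^{-1/5}\log m)$. A vertex incident with at least $m^{2/5}$ colours is undominated with probability at most $(1-\theta^2)^{m^{2/5}}\le1/(4m)$. So some selection of size at most $4\theta m$ dominates all such vertices.

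While some undominated vertex has more than $m^{3/5}$ undominated neighbours, select it together with its fewer than $m^{2/5}$ colours. This happens at most $m^{2/5}$ times. In a complete graph at most $m^{3/5}+1$ vertices remain undominated, and we select them too. ∎

## 3. Dimension and growth

We use a variant of Bedert's compression arguments [1].

**Observation.** Give the elements of $X\subseteq G$ positive real weights with distinct subset sums. Among the multisets from $X$ with a given sum in $G$, any one of least weight has dissociated support.

Indeed, if two different subsets of the support had the same sum in $G$, we could replace the heavier by the lighter.

### Proof of Theorem 3

We may assume that $D$ is an integer. We may also assume that $\Gamma$ is centred, since adjoining $0$ and negatives does not change the dimension.

**Step 1: an almost invariant distribution.** For $x_1,\dots,x_r\in\Gamma$, let $P$ be the law of $\sum_i(N_i-N_i')x_i$, where the $N_i,N_i'$ are independent Poisson variables of mean $1/2$. Averaging over $\xi\in\operatorname{Hom}(G,\mathbb R/\mathbb Z)$, we have
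$$P(z)=\mathbb E_\xi\,w(\xi)e^{2\pi i\xi(z)},\qquad w(\xi)=\exp\sum_{i=1}^r\bigl(\cos2\pi\xi(x_i)-1\bigr).$$
In particular, $P$ is even and $P(0)=\max P$.

Start with $r=0$. While some $x\in\Gamma$ has $P(x)\le P(0)/2$, append $x$ to the sequence. Since $e^{-u}\le1-u/4$ on $[0,2]$, the new value at $0$ is at most
$$P(0)-\tfrac14\bigl(P(0)-P(x)\bigr)\le\tfrac78P(0).$$
Thus $P(0)\le(7/8)^r$ after $r$ steps.

On the other hand, with probability at least $1/2$ the random sum has at most $2r$ terms from $\{\pm x_i\}$. Apply the Observation with weights in $[1,1+1/(2r))$. Every such sum then has a representation with at most $2r$ terms, of which at most $D$ are distinct. For $r\ge D$, there are at most $\sum_{i\le D}\binom{2r}{i}^2\le(2er/D)^{2D}$ such representations. Hence
$$\tfrac12(2er/D)^{-2D}\le P(0)\le(7/8)^r,$$
and the process stops with $r\le CD$.

For the final $P$, put $q(z)=\log(P(0)/P(z))\in[0,\infty]$. Since $P(0)\ge e^{-r}$,
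$$q\le1\ \text{ on }\Gamma,\qquad\sum_ze^{-q(z)}\le e^{CD}.\tag{1}$$

**Step 2: a parallelogram inequality.** We claim that
$$q(z+x)+q(z-x)\le2q(z)+2q(x).\tag{2}$$
This is the inequality of Regev and Stephens-Davidowitz [11], in the heat-kernel setting of Price [10]. We give a direct proof by Ginibre's change of variables [5].

Since $|G|$ is odd, $(\alpha,\beta)\mapsto(\alpha-\beta,\alpha+\beta)$ is a bijection on pairs of characters. Therefore
$$K(a,b):=P(a+b)P(a-b)=\mathbb E_{\alpha,\beta}\,w(\alpha-\beta)w(\alpha+\beta)\,e^{4\pi i\alpha(a)}e^{-4\pi i\beta(b)}.$$
The kernel
$$w(\alpha-\beta)w(\alpha+\beta)=e^{-2r}\exp\Bigl(2\sum_i\cos2\pi\alpha(x_i)\cos2\pi\beta(x_i)\Bigr)$$
is positive semidefinite, as one sees by expanding the exponential. Hence so is $K$, and $K(a,b)^2\le K(a,a)K(b,b)$. Taking $a=(z+x)/2$ and $b=(z-x)/2$ gives (2).

**Step 3: telescoping.** For $j\in\mathbb Z$, let $L_j=\{z:q(z)\le2^j\}$. These sets are centred, and (2) gives $L_j+L_j\subseteq L_{j+2}$.

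Take any $2^j$ elements of $\Gamma$, where $j\ge1$. By (1) and (2), we can choose their signs one at a time so that the signed sum lies in $L_j$. After reversing all signs if necessary, at most half are negative. Hence $2^j\Gamma\subseteq L_j+2\cdot(2^{j-1}\Gamma)$, and so
$$2^j\Gamma+L_j\subseteq L_{j+2}+2\cdot(2^{j-1}\Gamma).$$

We now use Ruzsa's covering argument. Choose a maximal $\Xi\subseteq L_{j+2}$ such that the translates $\xi+2\cdot L_{j-3}$, $\xi\in\Xi$, are disjoint. These translates lie in $L_{j+4}$, and doubling is injective, so $|\Xi|\le|L_{j+4}|/|L_{j-3}|$. By maximality, $L_{j+2}\subseteq\Xi+2\cdot L_{j-1}$. Therefore
$$|2^j\Gamma+L_j|\le\frac{|L_{j+4}|}{|L_{j-3}|}\,|2^{j-1}\Gamma+L_{j-1}|.$$
Also $\Gamma+L_0\subseteq L_2$. The product of the ratios telescopes, giving $|2^J\Gamma|\le|L_{J+4}|^8$. Choose $J$ with $D\le2^J<2D$. By (1), we obtain $|D\Gamma|\le e^{CD}$.

**Step 4: large $m$.** Any sequence of more than $D$ elements of $\Gamma$ has a nonempty subsequence with a vanishing signed sum. Removing such subsequences repeatedly shows that
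$$m\Gamma\subseteq D\Gamma+2\cdot(\lfloor m/2\rfloor\Gamma).$$
Iterating this inclusion $O(\log(2+m/D))$ times proves the theorem. ∎

**Corollary 6.** *If $A\subseteq G$ has no unique sum, then $\log p\le C\dim(A-a_0)$ for some $a_0\in A$.*

*Proof.* For each $a\in A$, choose $u,v\in A\setminus\{a\}$ with $2a=u+v$, and draw arrows from $a$ to $u$ and $v$. Let $X$ be a minimal nonempty subset of $A$ with no outgoing arrow. It is strongly connected and has at least two elements. Translate so that $0\in X$, and put $d=\dim A$.

Give $a\in X$ the weight $w(a)=1-3^{-r}$, where $r$ is the directed distance from $a$ to $0$. For $a\ne0$, its two out-neighbours satisfy
$$w(u)+w(v)<2-3^{1-r}<2w(a).$$
Perturb the weights on $X\setminus\{0\}$ so that they have distinct subset sums, keeping $w(u)+w(v)<2w(a)$.

Every element of the subgroup $\langle X\rangle$ is the sum of a multiset from $X\setminus\{0\}$. A multiset of least weight has no repeated element, and by the Observation it is dissociated. Hence $\langle X\rangle\subseteq dA$. Theorem 3 gives $p\le|dA|\le e^{Cd}$. ∎

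## 4. Proof of Theorem 1

By Corollary 6, it suffices to prove the following.

**Proposition 7.** *If $A\subseteq G$ has no unique sum and $n=|A|\le(\log p)^2$, then $\dim A\le C\sqrt n$.*

### 4.1. Entropy set-up

Write $H$ for Shannon entropy and $\mathrm{KL}$ for relative entropy. A *Poisson sum on $X$ of intensity $t$* is a sum $\sum_{x\in X}N_xx$, where the $N_x$ are independent Poisson variables whose means add up to $t$. We use three standard facts.

**(E1)** For independent $G$-valued random variables, $H(X)\le H(S+X)$ and
$$H\Bigl(S+\sum_iX_i\Bigr)-H(S)\le\sum_i\bigl(H(S+X_i)-H(S)\bigr).$$
This is the Kaimanovich–Vershik inequality [8].

**(E2)** Suppose that the support of $S$ is a subgroup containing $X$. Then any Poisson sum on $X$ of intensity at most $t$ has entropy at most
$$H(S)+t\max_{x\in X}\mathrm{KL}(S+x\,\|\,S).$$
To see this, split the sum into $m$ independent identically distributed parts, apply (E1), and let $m\to\infty$. The derivative of $H(S+N_xx)$ with respect to $\mathbb EN_x$ at zero is $\mathrm{KL}(S+x\,\|\,S)$.

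**(E3)** A family of at most $m$ nonnegative integer random variables with total mean at most $t$ has joint entropy at most
$$t\log(1+m/t)+m\log(1+t/m).$$
This follows by comparison with independent geometric variables.

Let $\mathcal H(t)$ be the supremum of the entropies of Poisson sums on $A$ of intensity at most $t$. Define
$$B=\max\Bigl(n^{1/4},\ \sup_{1\le t\le n}\mathcal H(t)/\sqrt t\Bigr).$$

Take a dissociated subset of $A$ of size $d$ and give each element a Poisson count of mean $1$. Condition on the positions and values of the counts exceeding $1$. The other counts are then independent fair bits, so $\mathcal H(d)\ge(2/e)d\log2$. Hence $\dim A\le CB^2$, and it remains to prove $B\le Cn^{1/4}$.

Fix $0<\delta<1/100$. We may assume that $n$ is large in terms of $\delta$. We will show that
$$\mathcal H(t)\le\bigl(C\delta^{1/4}B+C_\delta n^{1/4}\bigr)\sqrt t\qquad(1\le t\le n),\tag{3}$$
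where $C$ is independent of $\delta$. Choosing $\delta$ with $C\delta^{1/4}\le1/2$ then completes the proof.

For $t\le n^{0.49}$, inequality (3) follows from (E3) with $m=n$. So fix $t$ with $n^{0.49}<t\le n$, and put
$$s=\delta\min(t,\sqrt n),\qquad\sigma_j=(2/3)^js,\qquad\rho_j=\frac1{10\sqrt{s\sigma_{j-1}}}.$$
Let $J$ be least with $\sigma_J\le n^{0.4}$. Then $1\le J\le C\log n$.

### 4.2. Removing the most popular differences

For $Q\subseteq G$ and $h\ge1$, the *$(Q,h)$-classes* are the components of the graph on $A$ that joins $a,a'$ when $|a-a'|_Q\le h$. A *move* adds at most $n^{0.4}$ elements to $Q$ and replaces $h$ by $10nh$.

Start from $(\varnothing,1)$. As long as some move reduces the number of classes by at least a tenth, make such a move. The process stops with
$$|Q|\le Cn^{0.4}\log n,\qquad\log h\le C\log^2n.$$
Call the final classes *fine*, and let $k$ be their number. By the stopping rule,
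$$\text{under any further move, at most }0.2k\text{ fine classes take part in mergers.}\tag{4}$$

Call the $(Q,10nh)$-classes *coarse*. Differences within a coarse class lie in
$$T=\{z:|z|_Q\le10n^2h\}.$$
Since $\log p\ge\sqrt n$, Lemma 4 applies to $T$. Order each coarse class by declaring $a<b$ when $\psi(a-b)<0$. The *top* of a fine or coarse class is its largest element. If $X,Y$ are classes with tops $x,y$, then $(x,y)$ is the only representation of $x+y$ in $X\times Y$.

Let $R$ be the set of the $k$ fine tops. Let $R_0\subseteq R$ consist of the tops of those fine classes that are also coarse classes. By (4), $|R_0|\ge0.8k$.

Fix a coarse top $x$, and note that $x\in R$. For each $y\in R_0$, choose a representation $x+y=u+v$ in $A$ with $\{u,v\}\neq\{x,y\}$. Neither $u$ nor $v$ lies in the class of $y$. For if $v$ did, then $|x-u|_Q\le nh$, so $u$ would lie in the coarse class of $x$, forcing $(u,v)=(x,y)$.

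Replacing $u,v$ by their fine tops gives $u_y,v_y\in R\setminus\{y\}$ with
$$|x+y-u_y-v_y|_Q\le2nh.\tag{5}$$
Distinct $y,y'\in R_0$ give distinct unordered pairs, because $|y-y'|_Q>10nh$. So the pairs $\{u_y,v_y\}$ form a graph $\mathcal G_x$ on $R$, possibly with loops, whose edges are labelled by $R_0$. The *degree* of a vertex is the number of edges containing it.

We claim that
$$\text{any set }U\text{ of at most }n^{0.4}\text{ vertices meets at most }0.2k\text{ edges of }\mathcal G_x.\tag{6}$$
Consider the move that adds the differences $x-u$, $u\in U$, to $Q$. If an edge $\{u,v\}$ with $u\in U$ has label $y$, then (5) shows that the classes of $y$ and $v$ merge. Thus (6) follows from (4).

For $1\le j\le J$, say that $x$ has *level $j$* if at least $\sigma_j$ vertices of $\mathcal G_x$ have degree at least $\rho_jk$. Call $x$ *rich* if it has no level.

Suppose that $x$ is rich, and let $d_1\ge d_2\ge\cdots$ be the degrees in $\mathcal G_x$. For $n^{0.4}<i\le s$, choose $j$ with $\sigma_j<i\le\sigma_{j-1}$. Then
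$$d_i<\rho_jk\le\frac{k}{10\sqrt{si}}.$$
These degrees sum to at most $0.2k$. Together with (6), this shows that the $\lfloor s\rfloor$ vertices of highest degree meet at most $0.4k$ edges. Deleting them gives:
$$\text{if $x$ is rich, $\mathcal G_x$ has a subgraph with at least $0.4k$ edges and degrees at most $2k/s$.}\tag{7}$$

Let $W$ consist of $0$ and the rich tops. Let $\Gamma_j$ consist of $0$ and all $\pm(x-u)$, where $x$ is a coarse top and $u$ has degree at least $\rho_jk$ in $\mathcal G_x$. Then $\Gamma_1\supseteq\dots\supseteq\Gamma_J$.

### 4.3. Entropy bounds for $\Gamma_j$ and $W$

Let $V=\sum_{g\in Q}\xi_gg$, where the $\xi_g$ are independent random integers with $\Pr(\xi_g=i)$ proportional to $\exp(-|i|/(2n^2h))$. Then $H(V)\le C|Q|\log(n^2h)\le n^{0.41}$. Moreover,
$$\Pr(V+z'=z)\le e^{1/n}\Pr(V=z)\qquad\text{whenever }|z'|_Q\le2nh.\tag{8}$$
Thus $V$ absorbs the errors in (5).

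For $n^{0.4}\le\ell\le n$, put
$$S_\ell=V+\sum_{r\in R}N_rr,$$
where the $N_r$ are Poisson of mean $\lambda=\ell/k$ and all the variables are independent. The support of $S_\ell$ is the subgroup generated by $Q\cup R$, and
$$H(S_\ell)\le n^{0.41}+B\sqrt\ell\le2B\sqrt\ell.\tag{9}$$

We will compare laws using the count vector $(N_r)$. If we add one point at $u$, the new law has density $N_u/\lambda$ with respect to the original law. If we add points at $u$ and $v$, the density is $N_uN_v/\lambda^2$ for $u\neq v$, and $N_u(N_u-1)/\lambda^2$ for $u=v$. Passing from count vectors to sums does not increase total variation distance, relative entropy, or the second moment of the density.

**Lemma 8.** *For $1\le j\le J$ we have $\dim\Gamma_j\le CB\sqrt s\,(2/3)^{j/4}$.*

*Proof.* Put $\ell=9/\rho_j$, which lies in $[n^{0.4},n]$, and let $S=S_\ell$.

Suppose we add a uniformly random point from a subset of $R$ of size at least $\rho_jk$. The resulting density is $M/\mathbb EM$, where $M$ is Poisson of mean at least $9$. So the law of $S$ changes by at most $1/6$ in total variation.

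Let $g=x-u$, where $u$ has degree at least $\rho_jk$ in $\mathcal G_x$. Choose a uniformly random edge $\{u,v\}$ containing $u$, and let $y$ be its label. Each of $y$ and $v$ is uniform on a subset of $R$ of size at least $\rho_jk$. By (5) and (8), the successive total variation distances between
$$S+g,\qquad S+g+y,\qquad S+v,\qquad S$$
are at most $1/6$, $1/n$ and $1/6$. Hence $S+g$ is within distance $1/2$ of $S$ for every $g\in\Gamma_j$.

Let $\beta$ be an independent fair bit. Since the laws of $S$ and $S+g$ share at least half their mass,
$$H(S+\beta g)-H(S)=I(\beta;S+\beta g)\le\tfrac12\log2.$$
If $g_1,\dots,g_d\in\Gamma_j$ are dissociated, then (E1) gives
$$d\log2=H\Bigl(\sum_i\beta_ig_i\Bigr)\le H(S)+\tfrac d2\log2.$$
By (9), $d\le CB(s\sigma_{j-1})^{1/4}$, as required. ∎

**Lemma 9.** *Every Poisson sum on $W$ of intensity at most $t$ has entropy at most $(2\sqrt\delta\,B+C_\delta n^{1/4})\sqrt t$.*

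*Proof.* Put $\ell=\delta t\ge s$ and $S=S_\ell$. Fix a rich top $x$. Let $Y$ be the set of edge labels of the subgraph in (7), and put
$$m=|Y|\ge0.4k,\qquad\mu=m\lambda\ge0.4\ell,\qquad\varepsilon=1/(\mu+1).$$
Let $y^*$ equal $0$ with probability $\varepsilon$, and otherwise equal a uniformly random $y\in Y$. Let $P_0,P_1,P_2$ be the laws of $S$, $S+x$ and $S+x+y^*$. Jensen's inequality gives
$$\mathrm{KL}(P_1\|P_0)-2\,\mathrm{KL}(P_1\|P_2)=\mathbb E_{P_1}\log\frac{P_2^2}{P_1P_0}\le\log\sum_z\frac{P_2(z)^2}{P_0(z)}.\tag{10}$$

Put $M=\sum_{y\in Y}N_y$. On count vectors, adding no point with probability $\varepsilon$, and a uniform point of $Y$ otherwise, has density
$$\varepsilon+(1-\varepsilon)\frac M\mu=\frac{1+M}{1+\mu}.$$
Since $\mathbb E(1+M)^{-1}\le1/\mu$, we get
$$\mathrm{KL}(P_1\|P_2)\le\mathbb E\log\frac{1+\mu}{1+M}\le\frac1\mu.$$

To bound the right side of (10), replace $x+y$ by $u_y+v_y$. By (5) and (8), this costs at most a factor $e^{1/n}$ in each probability. Hence
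$$\sum_z\frac{P_2(z)^2}{P_0(z)}\le e^{2/n}\,\mathbb E\bigl(\varepsilon N_x/\lambda+(1-\varepsilon)\phi\bigr)^2,\tag{11}$$
where $\phi$ is the density obtained by adding the points $u_y,v_y$ for a uniform $y\in Y$.

Define
$$\zeta_u=\frac{N_u}{\lambda}-1,\qquad\zeta_{uv}=\zeta_u\zeta_v\quad(u\ne v),\qquad\zeta_{uu}=\frac{N_u(N_u-1)}{\lambda^2}-\frac{2N_u}{\lambda}+1.$$
These variables, indexed by vertices and unordered pairs, are orthogonal and have mean zero. Their variances are $1/\lambda$, $1/\lambda^2$ and $2/\lambda^2$ respectively. We have
$$\phi=1+\frac1m\sum_{y\in Y}\bigl(\zeta_{u_y}+\zeta_{v_y}+\zeta_{u_yv_y}\bigr).$$
The $m$ edges are distinct, and each vertex occurs at most $4k/s$ times among their $2m$ endpoints. Therefore
$$\operatorname{Var}\phi\le\frac{8k}{sm\lambda}+\frac2{m\lambda^2}\le\frac{25n}{s\ell}.$$
Also $\operatorname{Var}(\varepsilon N_x/\lambda)=\varepsilon^2/\lambda\le Cn/(s\ell)$. Combining these bounds with (10) and (11),
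$$\mathrm{KL}(S+x\,\|\,S)\le\frac5\ell+\frac2n+\log\Bigl(1+\frac{Cn}{s\ell}\Bigr).$$

After multiplication by $t$, the right side is at most $C_\delta n^{1/4}\sqrt t$. For $t\le\sqrt n$, use $s\ell=\delta^2t^2$ and $\log(1+z)\le4z^{1/4}$. For $t>\sqrt n$, use $s\ell=\delta^2t\sqrt n$ and $\log(1+z)\le z$. The lemma now follows from (E2) and (9). ∎

### 4.4. A decomposition of $A$

**Lemma 10.** *There are $Z,F\subseteq G$ with $|Z|\le8n/s$ and $|F|\le Cn^{0.48}\log^2n$ such that*
$$A\subseteq Z+2W-2W+\sum_{j=1}^J5^{j+1}\Gamma_j+T',\tag{12}$$
*where $T'=\{z:|z|_{Q\cup F}\le\exp(C\log^2n)\}$.*

*Proof.* Put $\Delta_j=2\Gamma_j+T$ for $j\ge1$, and $\Delta_0=W-W+\Delta_1$. These sets are centred, and $\Delta_0\supseteq\dots\supseteq\Delta_J$.

Each top $x$ of level $j\ge1$ has a set of at least $\sigma_j$ vertices of degree at least $\rho_jk$ in $\mathcal G_x$. Let $K_j$ be a maximal family of tops of level $j$ for which these sets are disjoint. Then $|K_j|\le n/\sigma_j$, and every top of level $j$ lies in $K_j+2\Gamma_j$. Put $K_0=\{0\}$.

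Every $a\in A$ differs from its coarse top by an element of $T$. We can therefore fix an index $i(a)\in\{0,\dots,J\}$ and an element $c(a)\in K_{i(a)}$ such that
$$a\in c(a)+\Delta_{i(a)}.$$

For $j=J,J-1,\dots,0$, we construct a set $Z_j$ with $|Z_j|\le8n/\sigma_j$ and a centred set $\Omega_j\supseteq\Delta_j$ such that
$$A\subseteq(Z_j+\Omega_j)\ \cup\ \bigcup_{i<j}(K_i+2\Delta_i+\Omega_j).\tag{13}$$
Begin with $Z_J=K_J$ and $\Omega_J=\Delta_J$.

Suppose that (13) holds for some $j\ge1$. Call $a\in A$ *settled* if it lies in the union over $i<j$. In particular, $a$ is settled if $i(a)<j$. Partition the unsettled elements into at most $|Z_j|+n/s$ nonempty *blocks*, so that each block $X$ has size at most $\lceil s\rceil$ and lies in $z_X+\Omega_j$ for some $z_X\in Z_j$.

*Colouring pairs of blocks.* Let $X,Y$ be distinct blocks. Since $4^{2\lceil s\rceil}<p$, some sum $x+y$ has only one representation $(x,y)$ in $X\times Y$. Choose a representation $x+y=u+v$ in $A$ with $\{u,v\}\neq\{x,y\}$.

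- If $u,v\in X\cup Y$, then they lie in the same block, and so $z_X-z_Y\in4\Omega_j$. Give $\{X,Y\}$ a special colour $*$.
- Otherwise, name $u,v$ so that $v\notin X\cup Y$ and $i(u)\ge\min(i(v),j)$. This is possible: if either index is less than $j$, take $v$ to have the smaller index, so that $v$ is settled. Give $\{X,Y\}$ the colour $c(u)$.

There are $O(n^{0.6})$ blocks and colours. Apply Lemma 5 to this complete graph. Let $F_j$ consist of $0$, the elements $\pm z_Y$ for selected blocks $Y$, and the elements $\pm c$ for selected colours $c\ne*$. Then $|F_j|\le Cn^{0.48}\log n$. Put $E=\Omega_j+F_j$.

*Claim.* Each block $X$ satisfies at least one of the following:

(a) $X\subseteq K_i+2\Delta_i+5E$ for some $i<j$;

(b) $z_X-z_{X'}\in4E$ for some block $X'\ne X$.

If $X$ is selected, or is joined to a selected block in colour $*$, then $X\subseteq5E$. So (a) holds with $i=0$. Otherwise we have an equation $x=v+u-y$ as above with $y\in E$ and $c(u)\in F_j$. It gives
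$$z_X\in v+\Delta_{i(u)}+2E.$$
If $i(v)<j$, then $\Delta_{i(u)}\subseteq\Delta_{i(v)}$, and (a) holds with $i=i(v)$. If $i(v)\ge j$, then $\Delta_{i(u)}\subseteq\Omega_j$, so $z_X\in v+3E$. In this case (a) holds if $v$ is settled, and (b) holds if $v$ lies in a block. This proves the claim.

Join two blocks when they are related as in (b). Among the non-isolated vertices of a graph, one can choose at most half so that each of the others has a chosen neighbour: take the smaller side of a bipartition of a spanning forest. Let $Z'$ consist of the elements $z_X$ for the chosen blocks. Then every block satisfying (b) lies in $Z'+5E$.

Consequently (13) holds for $j-1$ with
$$Z_{j-1}=Z'\cup K_{j-1},\qquad\Omega_{j-1}=5(\Omega_j+F_j)+2\Delta_{j-1}.$$
The size bound is preserved, since
$$|Z_{j-1}|\le\frac12\Bigl(\frac{8n}{\sigma_j}+\frac ns\Bigr)+\frac n{\sigma_{j-1}}\le\frac{8n}{\sigma_{j-1}}.$$

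At $j=0$ we obtain
$$A\subseteq Z_0+2\Delta_0+\sum_{j=1}^J5^j(2\Delta_j+F_j).$$
Take $Z=Z_0$ and $F=\bigcup_jF_j$, and expand the $\Delta_j$ to get (12). ∎

### 4.5. Proof of (3)

Fix a decomposition (12) of each $a\in A$, and substitute it into a Poisson sum $\sum_aN_aa$ of intensity at most $t$. The entropy of the sum is at most the sum of the entropies of its parts, whether or not they are independent. Put $N=\sum_aN_a$, so that $\mathbb EN\le t$ and $H(N)\le C\log n$.

**The $Z$ part.** Apply (E3) with $m=8n/s$. For $t\le\sqrt n$, the bound is at most $t\log(1+8n/(\delta t^2))+t$. For $t>\sqrt n$, it is at most $2\sqrt{mt}$, with $m=8\sqrt n/\delta$. Both quantities are at most $C_\delta n^{1/4}\sqrt t$.

**The four $W$ parts.** Up to sign, each is a Poisson sum on $W$ of intensity at most $t$. Lemma 9 bounds their entropies.

**The $T'$ part.** Condition on $N$ and count coefficient vectors. The entropy is at most
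$$H(N)+C|Q\cup F|\log^2n\le Cn^{0.48}\log^4n\le n^{1/4}\sqrt t,$$
since $t>n^{0.49}$.

**The $\Gamma_j$ parts.** Given $N$, the $j$th part lies in $(5^{j+1}N)\Gamma_j$. Put $D=B\sqrt s$, and let $D_j=CD(2/3)^{j/4}\ge1$ be the bound from Lemma 8. By Theorem 3 and Jensen's inequality, these parts have total entropy at most
$$J\,H(N)+C\sum_{j=1}^JD_j\log\Bigl(2+\frac{5^{j+1}t}{D_j}\Bigr)\le C\log^2n+CD\log(2+t/D).$$
The last term is at most $C(D+D^{3/4}t^{1/4})$. Since $s\le\delta t$ and $s\le\sqrt n\le B^2$, we have $D\le\sqrt\delta\,B\sqrt t$ and
$$D^{3/4}t^{1/4}=B^{3/4}s^{1/8}(st)^{1/4}\le\delta^{1/4}B\sqrt t.$$

Adding the four estimates proves (3). This completes the proofs of Proposition 7 and of the lower bound in Theorem 1. The matching upper bound for $m(p)$ is Bedert's [1, Theorem 5]. ∎

## 5. Proof of Theorem 2

Let $A$ have no unique difference, and let $n=|A|$. We may assume that $p>3^{n/2}+1$, so in particular $p\ge5$. An *equation* will mean an identity $a_1+a_2=a_3+a_4$ with all $a_i\in A$.

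Given $F\subseteq A$, say that distinct $a,a'\in A$ are *linked* if they occupy two places in an equation whose other two places are occupied by elements of $F$. Call a component of the resulting graph *free* if it is disjoint from $F$. Enlarging $F$ preserves all links.

### 5.1. Finding the symmetry

**Lemma 11.** *After translating $A$, there is $F\subseteq A$ with $|F|\le Cn^{4/5}\log n$ such that each free component either has at least three elements or is a pair $\{x,-x\}$ with $x\neq0$.*

*Proof.* Given a family of disjoint subsets of $A$ of size at most two, form a coloured graph on the family as follows. Join $X$ and $Y$ if the four places of some equation are occupied, in some order, by an element of $X$, an element of $Y$, an element outside $X\cup Y$, and an arbitrary element $c$. Choose one such equation and use $c$ as the colour.

Apply Lemma 5, and add to $F$ the selected colours and the elements of the selected sets. Then every dominated $X$ either meets $F$ or is linked to an element outside $X$. We carry out this procedure twice.

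First use the family of singletons. For $a\ne b$ there is an equation $a+d=b+c$ with $c\ne a$ and $d\ne b$. One of $c,d$ lies outside $\{a,b\}$, since otherwise $2a=2b$. So the graph is complete, and all its vertices can be dominated. Afterwards every free component has at least two elements.

Next use the family of free components of size two. Let $X=\{a,a'\}$ and $Y=\{b,b'\}$ be non-adjacent. Since $|G|$ is odd, we can label them so that $a-a'\ne b-b'$. Take an equation $a+d=b+c$ with $c\ne a$ and $d\ne b$. Then $c,d\in X\cup Y$, and there are nine possibilities for $(c,d)$.

- The choices $(a',a')$, $(b',b')$ and $(b,a)$ force $a=b$. The choice $(a',b')$ contradicts the labelling.
- The choice $(b',a')$ gives $a+a'=b+b'$.
- In the remaining four choices, an element of one pair forms a three-term progression with the two elements of the other. Whenever such a progression exists, call $\{X,Y\}$ *exceptional*.

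Two distinct elements extend to a three-term progression in at most three ways. So if there are undominated pairs, one of them has at most six exceptional undominated partners. It also has at most $n^{3/5}$ undominated neighbours. Hence all but $n^{3/5}+6$ of the undominated pairs have the same sum. Add the elements of the other undominated pairs to $F$, and translate $A$ so that the common sum is $0$. ∎

Call the free components with at least three elements *large*.

### 5.2. A presentation matrix

Let $\Lambda\le\mathbb Z^A$ be generated by the vectors $e_{a_1}+e_{a_2}-e_{a_3}-e_{a_4}$ of all equations. The torsion subgroup of $\mathbb Z^A/\Lambda$ has order at least $p$. Otherwise, as in Lemma 4, $A$ would embed in $\mathbb R$ with all equations preserved, and its largest and smallest elements would give a unique difference.

Choose one root in each free component. A link between $a$ and $a'$ expresses $e_a$, modulo $\Lambda$, as $\pm e_{a'}$ plus two signed generators from $F$. Use a spanning forest of links to eliminate all generators except the roots and the elements of $F$.

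This gives a presentation matrix $(M_F\mid M)$ for $\mathbb Z^A/\Lambda$, with one row for each equation. The columns of $M_F$ are indexed by $F$, and its rows have $\ell^1$-norm at most $8n$. The columns of $M$ are indexed by the free components. Each place of an equation that lies in a free component contributes $\pm1$ to that column.

**Lemma 12.** *Every square submatrix of $M$ has determinant at most $3^{n/2}$ in absolute value.*

*Proof.* Suppose that a row has an entry of absolute value at least $3$ in the column of a pair $\{x,-x\}$. An equation lying entirely within this pair is trivial and gives a zero row. So exactly three places lie in the pair, and they contribute the same sign. After possibly replacing $x$ by $-x$, the equation is therefore
$$x+x=(-x)+3x.$$
The entry is $\pm3$. The row has at most one other nonzero entry, namely $\pm1$ in the column of the component containing $3x$.

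Now let $M'$ be an $r\times r$ submatrix. Call a row of $M'$ *special* if it has an entry $\pm3$ in a pair column, and call that column its *head*. If two special rows have the same head, replace one by their sum or difference, chosen to have $\ell^1$-norm at most $2$. We may thus assume that the heads are distinct. Every other row has $\ell^1$-norm at most $4$, and its entries in pair columns have absolute value at most $2$.

For each special row with two nonzero entries, draw an arrow from its head to its other column. Multiplication by $3$ is injective. So a pair column receives at most one arrow, and the column of a large component $Y$ receives at most $|Y|$. There is no directed cycle. A cycle of length $j\le n/2$ would give $3^jx=\pm x$ with $x\ne0$, contrary to $p>3^{n/2}+1$.

The special rows therefore split into maximal chains. Each chain ends in a row with only one nonzero entry, or in a pair column that is not a head, or in a large column.

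Divide every large column by $\sqrt2$. Each non-special row now has squared Euclidean norm at most $8$, since an original entry $c$ contributes at most $2|c|$. By the Cauchy–Binet formula, a chain of $v$ rows has Gram determinant at most
$$9^v+9^{v-1}+\dots+1<\tfrac98\,9^v,$$
as in [4]. If the chain ends in a row with only one nonzero entry, its Gram determinant is exactly $9^v$.

The number of chains ending in pair columns is at most the number of columns that are not heads. This equals the number of non-special rows. So the factor $9/8$ from each such chain is cancelled by a factor $8/9$ from a non-special row.

The Gram determinant of all the rows is at most the product of the Gram determinants of the chains and of the non-special rows. Undoing the scaling, we obtain
$$(\det M')^2\le9^r\prod_{Y}2\,(9/8)^{|Y|},$$
where $Y$ runs over the large columns of $M'$. Each pair column contributes $9=3^2$ to the right side. Each large column contributes $18(9/8)^{|Y|}$, which is at most $3^{|Y|}$ because $|Y|\ge3$. The components are disjoint, so $(\det M')^2\le3^n$. ∎

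Take a nonzero minor of $(M_F\mid M)$ of the largest possible order. It is divisible by the order of the torsion subgroup, so its absolute value is at least $p$. Expand it along its columns from $M_F$. There are at most $n^{|F|}$ terms. Each is a product of a minor of $M_F$, bounded by $(8n)^{|F|}$, and a minor of $M$. Lemma 12 gives
$$p\le(8n^2)^{|F|}\,3^{n/2}.$$
Since $|F|\le Cn^{4/5}\log n$, this proves the inequality in Theorem 2. Together with Straus's upper bound, it gives $f(p)=(2+o(1))\log_3p$. ∎
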